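# THE ACCURACY OF EDGEWORTH EXPANSIONS FOR SUMS AND SAMPLE QUANTILES UNDER STRONG MIXING

Claude

*Autonomous unpublished manuscript*

This paper determines how far the Edgeworth expansion for a stationary sequence is valid under a fast *polynomial* strong mixing rate, moments and a Cramér type condition, with no Markov type assumption. The remainder $R_n$ after the term of order $n^{-1}$ satisfies $\sum_{N\le n<2N}R_n^2=O(N^{-3/2+\varepsilon})$. Conversely, up to a factor $N^{\varepsilon}$, every pattern of errors allowed by this bound occurs for infinitely many $N$. The sharp exponent of the error is therefore $3/4$ over all sample sizes and $5/4$ over almost all sample sizes. The exponent $3/4$ is also sharp for sample quantiles, and it is the minimax exponent for estimating the distribution of the standardized sample mean.

**1. Introduction.** Higher order inference for time series rests largely on the theorem of Götze and Hipp (1983). It gives Edgeworth expansions of all orders under a mixing condition, a conditional Cramér condition and an *approximate Markov condition*. Lahiri (1993, 1996) relaxed the moment assumptions and allowed polynomial rates. Götze and Künsch (1996) used this framework for the block bootstrap, and Lahiri and Sun (2009) used it for a Berry–Esseen theorem for sample quantiles. The Markov condition serves to factorize characteristic functions, and it is hard to verify outside structured models. This paper asks what remains of the theory without it.

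To state the answer, let $S_n=X_1+\cdots+X_n$ be the partial sums of a stationary sequence. Let $R_n$ be the uniform error of the Edgeworth approximation to the distribution function of $S_n$, with the terms of orders $n^{-1/2}$ and $n^{-1}$ included. For independent variables, $R_n=O(n^{-3/2})$. Under mixing we prove that

$$\sum_{N\le n<2N}R_n^2=O(N^{-3/2+\varepsilon}),\tag{1.1}$$

and that nothing essentially stronger is true. Thus the term of order $n^{-1/2}$ is always valid, with remainder $O(n^{-3/4+\varepsilon})$. The term of order $n^{-1}$ is valid outside a set of sample sizes with counting function $O(N^{1/2+\varepsilon})$, but it *can fail* on such a set. It can fail even when the marginals are normal and every moment of $S_n$ agrees with its value under independence up to an error smaller than any power of $n$.

Earlier results that use only mixing coefficients stop, as far as we know, at the Berry–Esseen scale for distribution functions. Tikhomirov (1980) obtained the rate $n^{-1/2}$ up to logarithms under exponential strong mixing, and Rio (1996) obtained $n^{-1/2}$ under uniform mixing; see Williams and Hafouta (2026) for recent work. Expansions outside the Götze–Hipp framework use other structure, such as a spectral gap [Fernando and Liverani (2021)] or a representation by independent innovations together with control of the characteristic function [Jirak, Wu and Zhao (2021)].

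Several ingredients of our proofs are classical. Low frequencies are treated by the differential equation method of Tikhomirov (1980), carried to higher order in the manner of Barbour (1986). High frequencies are treated by van der Corput's averaging over shifts, and by an angle between past and future as in prediction theory [Helson and Szegő (1960), Ibragimov and Rozanov (1978)]. The counterexamples use the hard-core expansion of one-dependent laws [Shearer (1985), Aaronson, Gilat, Keane and de Valk (1989)]. They perturb an independent sum only at its two ends, as do the lower bounds of Jirak (2026) for a different problem.

Section 2 gives the conditions, two examples and the results. Section 3 contains the proofs.

## 2. Main results.

2.1. *Conditions.* Let $\{X_i\}_{i\in\mathbb Z}$ be strictly stationary and real valued, let $\mathcal F_u^v=\sigma\langle X_i:u\le i\le v\rangle$, and let $\iota=\sqrt{-1}$. Write $\alpha(k)$ and $\beta(k)$ for the coefficients of strong mixing and absolute regularity between $\mathcal F_{-\infty}^0$ and $\mathcal F_k^\infty$, so that $\alpha(k)\le\beta(k)$. Let $\chi_{r,n}$ be the $r$th cumulant of $S_n$, and put $\chi_r=\lim\chi_{r,n}/n$ and $\sigma^2=\chi_2$.

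We treat two cases together. In the *nonlattice case* put $\mathbb T=\mathbb R$. In the *lattice case* $X_1$ is integer valued and $\mathbb T=[-\pi,\pi]$. Define

$$\gamma_m(t)=\sup|E[Ue^{\iota tS_m}V]|,$$

where $U$ is $\mathcal F_{-\infty}^0$-measurable, $V$ is $\mathcal F_{m+1}^\infty$-measurable and $|U|,|V|\le1$. This is nonincreasing in $m$. For $a>0$ and an integer $M\ge1$, the conditions are:

(A.1) $E|X_1|^a\le M$ and $\sigma^2\ge1/M$.

(A.2) $\alpha(k)\le Mk^{-a}$ for all $k\ge1$.

(A.3) $\gamma_M(t)\le1-(t^2\wedge1)/M$ for all $t\in\mathbb T$.

For independent variables $\gamma_m(t)=|Ee^{\iota tX_1}|^m$. Then (A.3) holds for some $M$ exactly when Cramér's condition holds or, in the lattice case, when the maximal span is one.

Put $s_n^2=\chi_{2,n}$ in the nonlattice case. In the lattice case put $s_n^2=\chi_{2,n}-1/12$, which is Sheppard's correction. With $\lambda_{r,n}=\chi_{r,n}/s_n^r$ and $z=(x-ES_n)/s_n$, let

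$$\Psi_n(x)=\Phi(z)-\frac{\lambda_{3,n}}6\Phi^{(3)}(z)+\frac{\lambda_{4,n}}{24}\Phi^{(4)}(z)+\frac{\lambda_{3,n}^2}{72}\Phi^{(6)}(z),$$

$$R_n=\sup_x|P(S_n\le x)-\Psi_n(x)|.$$

Here $\Phi$ is the standard normal distribution function. The supremum is over $\mathbb R$, or over $\mathbb Z+1/2$ in the lattice case. For independent variables satisfying (A.3) and having all moments, $R_n=O(n^{-3/2})$ [Petrov (1975), Kolassa and McCullagh (1990)].

2.2. *Examples.*

EXAMPLE 2.1. Let $\Gamma(t)=E|E(e^{\iota tX_0}\mid X_i:i\ne0)|$. The conditional Cramér condition

$$\sup\{\Gamma(t):t\in\mathbb T,\ |t|\ge1\}<1\tag{2.1}$$

implies (A.3) for large $M$. Indeed, $\gamma_m\le\Gamma$. Also $2(1-\Gamma(t))=\inf E|e^{\iota tX_0}-W|^2$, the infimum being over unimodular functions $W$ of $(X_i)_{i\neq0}$. Squaring $W$ gives $1-\Gamma(2t)\le4(1-\Gamma(t))$, and iterating this handles $|t|<1$.

EXAMPLE 2.2. Let $F$ be the distribution function of $X_0$, let $p\in(0,1)$, and let $\xi_p=F^{-1}(p)$. Write $\sigma^2(y)$ and $\chi_3(y)$ for the limiting cumulants of the sequence $I(X_i\le y)$. Suppose that (A.2) holds with $a>1$ and that

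(Q) $F$ is continuous at $\xi_p$, $\sigma^2(\xi_p)>0$, and $I(X_0\le\xi_p)$ is not almost surely a function of $(X_i)_{i\ne0}$.

Conditions (C.1) and (C.5) of Lahiri and Sun (2009) imply (Q). We claim that the sequences $I(X_i\le y)$ satisfy (A.1)–(A.3), with one $M$, for all $y$ near $\xi_p$.

By dominated convergence, $\sigma^2(y)$ is continuous at $\xi_p$. Put $G_y=P(X_0\le y\mid X_i:i\ne0)$. Then $E|G_y-G_{\xi_p}|=|F(y)-p|$, so $EG_y(1-G_y)$ is bounded away from zero near $\xi_p$. Finally, as in Lemma 3.3 of Lahiri and Sun (2009),
$$|G_ye^{\iota t}+1-G_y|\le1-2G_y(1-G_y)\sin^2(t/2).$$

2.3. *The Theorems.*

THEOREM 2.1. *Let $\varepsilon\in(0,1/2)$, and suppose that* (A.1)–(A.3) *hold with $a=2000/\varepsilon$. There is a constant $C=C(\varepsilon,M)$ such that, for all $N\ge C$,*

$$\sum_{N\le n<2N}R_n^2\le CN^{-3/2+\varepsilon}.$$

In particular, for $\theta\ge3/4$,

$$R_n=O(n^{-3/4+\varepsilon}),\qquad\#\{n\le N:R_n>n^{-\theta}\}=O(N^{2\theta-3/2+\varepsilon}).\tag{2.2}$$

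We have not tried to optimize $a$. The next result is the converse.

THEOREM 2.2. *Let $\nu$ be a law with mean $\mu$ and all moments finite. Suppose that $\nu$ satisfies Cramér's condition or is concentrated on $\mathbb Z$ with maximal span one. Let $S_n'$ be a sum of $n$ independent variables with law $\nu$, and let $\varepsilon\in(0,1/2)$. There are $C,c>0$, depending only on $\nu$ and $\varepsilon$, with the following property.*

*Let $N_1\ge C$ and $N_{j+1}\ge2^{N_j}$ be integers. Let $|x_n-n\mu|\le1$, with $x_n\in\mathbb Z$ in the lattice case. Let $r_n\ge0$ satisfy*

$$\sum_{N_j\le n<2N_j}r_n^2\le N_j^{-3/2-\varepsilon},\qquad j\ge1.$$

*Then there is a stationary sequence with marginal law $\nu$ such that:*

(i) *$\beta(k)\le C\exp(-k^c)$ for all $k$, and the supremum in* (2.1) *is at most $1-c$;*

(ii) *$|ES_n^r-E(S_n')^r|\le C(r,\nu,\varepsilon)\exp(-n^c)$ for all $n,r\ge1$;*

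(iii) *$P(S_n\le x_n)-P(S_n'\le x_n)\ge r_n$ and $R_n\ge r_n$ whenever $N_j\le n<2N_j$;*

(iv) *the law of $(X_1,\dots,X_{N_1})$ is within $CN_1^{-c}$ of $\nu^{\otimes N_1}$ in total variation.*

These sequences satisfy (A.1)–(A.3) for every $a$, with $M=M(a,\nu,\varepsilon)$. Concentrating $r_n$ on one $n$ in each block shows that the exponent $3/4$ is sharp. Spreading it evenly gives $R_n\ge n^{-5/4-\varepsilon}$ on entire blocks. Intermediate choices show that the count in (2.2) is sharp for $3/4<\theta<5/4$. By (ii), further Edgeworth terms do not reduce the error.

Expansions of all orders fail even under finite dependence.

THEOREM 2.3. *Let $0<\delta_n\to0$, and let $S_n'$ be a sum of $n$ independent uniform variables on $[0,1]$. There is a stationary $4$-dependent sequence of uniform variables that satisfies* (2.1)*, for which $ES_n^r=E(S_n')^r$ whenever $r\le n-3$, and for which*

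$$|P(S_n\le n/2)-P(S_n'\le n/2)|\ge\delta_nn^{-3/2}\quad\text{for infinitely many }n.$$

Hence the Markov condition cannot be deleted from the theorem of Götze and Hipp (1983), and it does not follow from finite dependence. Under *exponential* mixing our results place the sharp exponent over all $n$ between $3/4$ and $3/2$. We have not determined it in that case.

Let $\hat\xi_n$ be the sample $p$th quantile of $X_1,\dots,X_n$, and let $\phi=\Phi'$.

COROLLARY 2.1. *Let $\varepsilon\in(0,1/4)$, and suppose that* (Q) *holds and that* (A.2) *holds with $a=2000/\varepsilon$. Then, uniformly for $y$ in a neighborhood of $\xi_p$,*

$$P(\hat\xi_n\le y)=\Phi(z)+\frac{\chi_3(y)}{6\sigma^3(y)\sqrt n}(z^2-1)\phi(z)+O(n^{-3/4+\varepsilon}),$$

*where $z=(nF(y)-\lceil np\rceil+1/2)/(\sigma(y)\sqrt n)$. For every continuous $F$ there is such a sequence for which the remainder at $y=\xi_p$ exceeds $n^{-3/4-\varepsilon}$ in absolute value for infinitely many $n$.*

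Finally, consider estimating $G_n(x)=P(S_n-ES_n\le xs_n)$ from $X_1,\dots,X_n$ in the nonlattice case. Let $\mathcal P(a,M)$ be the class of laws satisfying (A.1)–(A.3) in that case.

COROLLARY 2.2. *Let $\varepsilon\in(0,1/4)$ and $a\ge2000/\varepsilon$.*

(a) *There is an estimator with $\sup_x|\hat G_n(x)-G_n(x)|=O_P(n^{-3/4+\varepsilon})$, uniformly over $\mathcal P(a,M)$.*

(b) *If $M\ge M(a,\varepsilon)$, then for all large $n$ and every estimator $\hat G_n$,*

$$\sup_{\mathcal P(a,M)}P\big(|\hat G_n(0)-G_n(0)|\ge n^{-3/4-\varepsilon}\big)\ge1/3.$$

The value $G_n(0)$ is unchanged by any positive Studentizing factor, so (b) also applies to the Studentized mean. Götze and Künsch (1996) obtained the rate $n^{-3/4+\varepsilon}$ for the block bootstrap under the Götze–Hipp conditions. By (b), no method can improve on that exponent over mixing classes.

**3. Proofs.** The letters $C,c$ denote positive constants that may change from line to line.

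In Lemmas 3.1–3.4 we assume the hypotheses of Theorem 2.1. Constants depend only on $\varepsilon$ and $M$, and $N$ is large. We subtract the mean from $X_i$, which does not change $\gamma_m$. Define $S_k$ for all $k\in\mathbb Z$ by $S_0=0$ and $S_k-S_{k-1}=X_k$, and put $H_n(t)=Ee^{\iota tS_n}$. Set

$$\delta=\varepsilon/25,\quad g=\lceil N^\delta\rceil,\quad h=\lceil N^{7\delta}\rceil,\quad t_1=N^{-1/2+\delta},\quad t_2=N^{-3\delta}.$$

Since $a=80/\delta$, we have $\alpha(g)^{1/2}+g^{-a}\le CN^{-40}$.

We use the covariance inequality [Doukhan (1994)]: if $U$ is $\mathcal F_{-\infty}^u$-measurable and $V$ is $\mathcal F_{u+k}^\infty$-measurable, then

$$|EUV-EU\,EV|\le C\alpha(k)^{1/2}\min\{\|U\|_2\|V\|_\infty,\|U\|_\infty\|V\|_2\}.\tag{3.1}$$

We also use the standard cumulant estimate, obtained by splitting each joint cumulant at its largest gap:

$$|\chi_r|\le C,\qquad|\chi_{r,n}-n\chi_r|\le C,\qquad2\le r\le12.\tag{3.2}$$

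Let $\hat\Psi_n$ be the Fourier–Stieltjes transform of $\Psi_n$. Put $\varrho(t)=1$ in the nonlattice case and $\varrho(t)=(t/2)/\sin(t/2)$ in the lattice case.

LEMMA 3.1. *For $N\le n<2N$,*

$$\int_{|t|\le t_1}|\varrho(t)H_n(t)-\hat\Psi_n(t)|\,|t|^{-1}dt\le CN^{-3/2+9\delta}.$$

PROOF. Fix $j\in[1,n]$. Let $0\le R\le4$ and $0\le l\le4-R$. Let $W$ be $\mathcal F_{j-lg}^{j+lg}$-measurable with $\|W\|_{10/(5-R)}\le C$. We claim that there is a polynomial $P_W$ of degree less than $R$ such that

$$E[We^{\iota tS_n}]=P_W(t)H_n(t)+O((g|t|)^R+N^{-40}),\qquad g|t|\le1.\tag{3.3}$$

For $R=0$ take $P_W=0$. For $R\ge1$, put $W_0=W-EW$, and let $V$ be the sum of the $X_i$ with $1\le i\le n$ and $|i-j|\le(l+1)g$. Two applications of (3.1) give $E[W_0e^{\iota t(S_n-V)}]=O(N^{-40})$. Expand $1-e^{-\iota tV}$ and use $\|V/g\|_{10}\le C$ to get

$$E[W_0e^{\iota tS_n}]=-\sum_{r=1}^{R-1}\frac{(-\iota tg)^r}{r!}E[W_0(V/g)^re^{\iota tS_n}]+O((g|t|)^R+N^{-40}).$$

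By Hölder's inequality, the claim for $R-r$ applies to $W_0(V/g)^r$. This proves (3.3) by induction.

Take $W=X_j$ and $R=4$, and sum over $j$. For some polynomial $P$ of degree at most three,
$$H_n'=PH_n+O(Ng^4t^4+N^{-39}).$$
Let $K(t)=\sum_{r=2}^4\chi_{r,n}(\iota t)^r/r!$. For $|t|\le N^{-9}$, Taylor's formula gives $H_n'/H_n=K'+O(N^5t^4)$. Hence $|P-K'|\le CN^{-31}$ on that interval, and all coefficients of $P-K'$ are $O(N^{-4})$. Therefore

$$H_n'=K'H_n+O(Ng^4t^4+N^{-4}),\qquad|t|\le t_1.$$

By (3.2), $\operatorname{Re}K$ decreases in $|t|$ on this range. Solving the equation gives $|H_n-e^K|\le C(Ng^4|t|^5+N^{-4}|t|)$.

In the lattice case $\log\varrho(t)=t^2/24+O(t^4)$. In both cases, expanding the exponential gives
$$|\varrho e^K-\hat\Psi_n|\le Ce^{-cNt^2}(t^4+N^2|t|^7+N^3|t|^9).$$
Integrating the last two bounds proves the lemma. □

LEMMA 3.2. (i) *If $m\ge N/2$ and $t_1\le|t|\le t_2$, then $\gamma_m(t)\le CN^{-30}$.*

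(ii) *There is $\eta=\eta(\varepsilon,M)>0$ such that $\gamma_h(t)\le1-\eta$ for all $t\in\mathbb T$ with $|t|\ge t_2$.*

PROOF. Symmetrization and (3.2) give $|H_\ell(t)|^2\le1-t^2\chi_{2,\ell}+Ct^4\ell^2$. So there are $c_0,t_*>0$ and $\rho\in(0,1)$ such that

$$|H_\ell(t)|\le\rho\quad\text{for }0<|t|\le t_*,\quad\ell=\lceil c_0/t^2\rceil.$$

(i) Arrange $g$ blocks of length $\ell$ alternately with $g+1$ gaps of length $g$, beginning and ending with a gap. The total length is $O(N^{1-\delta})$, so it suffices to bound $\gamma$ at this length.

Let $T_j$ be the sum over gap $j$, and put $\Delta_j=(e^{\iota tT_j}-1)I(|T_j|\le g^2)$. Then $|\Delta_j|\le d:=t_2g^2\le C/g$. Replacing every $e^{\iota tT_j}$ by $1+\Delta_j$ costs at most $Cg^{1-a}$.

Expand $\prod_j(1+\Delta_j)$ as a sum over sets $A$ of gaps. In the term indexed by $A$, apply (3.1) at each gap outside $A$. At least $g-2|A|$ blocks have both neighboring gaps outside $A$, and each such block contributes the factor $H_\ell(t)$. Hence

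$$\gamma_m(t)\le Cg^{1-a}+\sum_Ad^{|A|}\big(\rho^{g-2|A|}+CgN^{-40}\big)\le C\rho^g+CgN^{-40},$$

where we used $(1+d/\rho^2)^{g+1}\le C$.

(ii) Delete a gap of length $k$ on each side of one block. For $0<|t|\le t_*$ this gives
$$\gamma_{\ell+2k}(t)\le\rho+Ck|t|+C\alpha(k)^{1/2}.$$
Fix $k$ large and then decrease $t_*$, so that the right side is at most $(1+\rho)/2$. If $|t|\ge t_2$, then $\ell+2k\le h$. For $|t|\ge t_*$ use (A.3). □

The next lemma takes the place of the Markov condition. It says that the variables $e^{\iota tS_k}$ are almost orthogonal.

LEMMA 3.3. *Let $t\in\mathbb T$, $|t|\ge t_2$ and $e_k=e^{\iota tS_k}$. If the complex sequence $(x_k)$ is supported in an interval of length $2N$, then*

$$E\Big|\sum_kx_ke_k\Big|^2\le N^{8\delta}\sum_k|x_k|^2.$$

PROOF. Put $e(x)=\sum x_ke_k$ and $|x|^2=\sum|x_k|^2$. The inner product

$$\langle x,y\rangle=E[e(x)\overline{e(y)}]+\sum x_k\bar y_k$$

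is translation invariant; let $\|\cdot\|$ be its norm. All vectors below have supports of diameter at most $6N$.

Write $x\prec y$ if, for some integer $u$, $x$ is supported in $(-\infty,u]$ and $y$ in $[u+h,\infty)$. In that case

$$\overline{e(x)}e(y)=Ue^{\iota t(S_{u+h}-S_u)}V,\qquad U=\overline{e(x)}e_u,\quad V=e(y)\bar e_{u+h}.\tag{3.4}$$

Here $U$ is $\mathcal F_{-\infty}^u$-measurable and $V$ is $\mathcal F_{u+h+1}^\infty$-measurable. If $\|x\|=\|y\|=1$, both have $L^2$ norm at most one and are bounded by $C\sqrt N$.

*Step 1.* We show that unit vectors $x\prec y$ satisfy $|\langle x,y\rangle|\le1-\theta$, where $\theta=(\eta/6)^2$.

Suppose not. By (3.4) and (3.1), $E|U|\,E|V|\ge1-2\theta$. Let $U_0=U/|U|$ and $V_0=V/|V|$, with $0/0=1$. Then $\|U-U_0\|_2^2\le2-2E|U|\le4\theta$, and likewise for $V$. Thus $E|UV-U_0V_0|\le4\sqrt\theta$. It follows that $\gamma_h(t)\ge1-\theta-4\sqrt\theta>1-\eta$, contrary to Lemma 3.2(ii).

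Consequently $\|x+y\|^2\le(2-\theta)(\|x\|^2+\|y\|^2)$ whenever $x\prec y$. Define $\kappa\in(0,1)$ by $2^{1-\kappa}=2-\theta$. Repeated bisection shows that the Gram matrix of unit vectors $x^1\prec\cdots\prec x^r$ has norm at most $2r^{1-\kappa}$.

*Step 2.* Let $x^r\prec\cdots\prec x^1\prec y^1\prec\cdots\prec y^r$ be unit vectors. We show that

$$\sum_{j=1}^r|\langle x^j,y^j\rangle|\le Cr^{1-\kappa/2}.\tag{3.5}$$

Apply (3.4) to each pair, with a common $u$. The middle factor is then the same for all $j$. For suitable unimodular $z_j$, the square of the left side of (3.5) is therefore at most

$$E\Big|\sum_jz_jU_jV_j\Big|^2=\sum_{j,k}z_j\bar z_kE[U_j\bar U_k]E[V_j\bar V_k]+O(r^2N^{-38}).$$

The matrix $(EU_j\bar U_k)$ has norm at most $2r^{1-\kappa}$ by Step 1. The matrix $(EV_j\bar V_k)$ is nonnegative definite with diagonal entries at most one. By Schur's inequality, their entrywise product has norm at most $2r^{1-\kappa}$. Since $r\le CN$, this proves (3.5).

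*Step 3.* Let $\tau(L)$ be the supremum of $\|x\|^2/|x|^2$ over $x$ supported in an interval of length $L$. Fix an integer $q\ge4$. Let $s(L)$ be the supremum of $|\langle x,y\rangle|$ over unit vectors $x$ supported in $[-L,-L/q]$ and $y$ supported in $[L/q,L]$.

Let $L\ge qh$, and let $x$ be supported in $[0,3L/2]$. By averaging, there is an integer $u\in[L/2,L]$ such that the restriction $x^0$ of $x$ to $(u-L/q,u+L/q)$ satisfies $|x^0|^2\le12|x|^2/q$. Let $x^-$ and $x^+$ be the remaining parts of $x$, on the left and on the right. Then

$$\|x^-+x^+\|^2\le(1+s(L))\tau(L)|x|^2,\qquad\|x^0\|^2\le12q^{-1}\tau(L)|x|^2.$$

Hence

$$\log\tau(3L/2)\le\log\tau(L)+s(L)+7q^{-1/2}.\tag{3.6}$$

Put $L_j=qh(3/2)^j$, and let $J\le3\log N$ be the first index with $L_J\ge2N$. Choose an integer $Q$ with $(3/2)^Q\ge2q$. For $j$ in one residue class modulo $Q$, the intervals $\pm[L_j/q,L_j]$ are at mutual distances at least $h$. So (3.5) gives $\sum_{j<J}s(L_j)\le CQJ^{1-\kappa/2}$.

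Since $\tau(L_0)\le qh+2$, iteration of (3.6) yields

$$\log\tau(2N)\le\log(qh+2)+CQJ^{1-\kappa/2}+21q^{-1/2}\log N.$$

Choose $q$ so that $21q^{-1/2}\le\delta/2$. For large $N$ the right side is at most $8\delta\log N$. □

LEMMA 3.4. *Let $I\subset\{t\in\mathbb T:|t|\ge t_2\}$ be an interval of length at most $t_2$, and let $w_n$ be measurable functions with $|w_n|\le1$. Then*

$$\sum_{N\le n<2N}\Big|\int_Iw_n(t)H_n(t)\,dt\Big|^2\le CN^{-3/2+17\delta}.$$

PROOF. Write $b_n$ for the integrals and put $B^2=\sum|b_n|^2$. Let $L=\lfloor N/2\rfloor$ and $m=N-L$, and define

$$\Theta(t)=\sum_{-L<u\le0}\ \sum_{N\le n<2N}\bar b_nw_n(t)e^{\iota t(S_{u+n}-S_u)}.$$

By stationarity, $E\int_I\Theta(t)\,dt=LB^2$. Every window $(u,u+n]$ contains $(0,m]$. Thus

$$\Theta(t)=e^{\iota tS_m}\sum_{u,v}c_{uv}(t)e^{-\iota tS_u}e^{\iota t(S_v-S_m)},$$

where $-L<u\le0$ and $m<v<2N$. The coefficients satisfy $\sum|c_{uv}|^2\le LB^2$ and $(\sum|c_{uv}|)^2\le N^3B^2$.

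By (3.1), the Gram matrix of the products $e^{-\iota tS_u}e^{\iota t(S_v-S_m)}$ is, up to entrywise errors $O(N^{-40})$, a tensor product of two Gram matrices. Each of these has norm at most $N^{8\delta}$ by Lemma 3.3. Hence

$$E|\Theta(t)|^2\le CN^{16\delta}LB^2.$$

If $s,t\in I$ and $|t-s|\ge t_1$, the definition of $\gamma_m$ and Lemma 3.2(i) give

$$|E\Theta(t)\overline{\Theta(s)}|\le\gamma_m(t-s)N^3B^2\le CN^{-27}B^2.$$

For $|t-s|<t_1$ use the Cauchy–Schwarz inequality. We obtain

$$L^2B^4\le E\Big|\int_I\Theta(t)\,dt\Big|^2\le C(t_1N^{16\delta}L+N^{-27})B^2,$$

and the lemma follows. □

PROOF OF THEOREM 2.1. In the nonlattice case we use smoothing by the Fejér kernel [Feller (1971), Section XVI.3, Lemma 1]. Since $|\Psi_n'|\le CN^{-1/2}$, it gives

$$R_n\le\frac1\pi\sup_x\Big|\int_{-N}^Ne^{-\iota tx}\frac{H_n(t)-\hat\Psi_n(t)}t\Big(1-\frac{|t|}N\Big)dt\Big|+CN^{-3/2}.$$

In the lattice case, at midpoints $x$ of the lattice of $S_n$, Fourier inversion gives

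$$P(S_n\le x)-\Psi_n(x)=-\frac1{2\pi}\int_{\mathbb R}e^{-\iota tx}\frac{\varrho(t)H_n(t)I(|t|\le\pi)-\hat\Psi_n(t)}{\iota t}\,dt.$$

For each $n$, choose $x$ at which the absolute value of the integral is at least half of its supremum. Apply Lemma 3.1 on $|t|\le t_1$ and Lemma 3.2(i) on $t_1\le|t|\le t_2$. The contribution of $\hat\Psi_n$ from $|t|>t_1$ is $O(\exp(-cN^{2\delta}))$. Hence

$$R_n\le CN^{-3/2+9\delta}+\Big|\int_{t\in\mathbb T,\ t_2\le|t|\le N}v_n(t)H_n(t)\,dt\Big|,\qquad|v_n(t)|\le C/|t|.$$

Divide the range of integration into intervals $I$ of length at most $t_2$, with $\sum_I\sup_I|t|^{-1}\le Ct_2^{-1}\log N$. Lemma 3.4 and Minkowski's inequality give

$$\Big(\sum_{N\le n<2N}R_n^2\Big)^{1/2}\le CN^{-1+9\delta}+CN^{-3/4+12\delta}\log N.$$

Since $\varepsilon=25\delta$, the theorem follows. □

We turn to the counterexamples, and the notation of the preceding proofs is now released. The sequences will be obtained from an independent sequence by *reordering some adjacent pairs*.

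Let $Y=\{Y_i\}$ be independent with law $\nu$ and characteristic function $\varphi$. For $j\ge1$, let $\{\zeta_u^{(j)}\}_{u\in\mathbb Z}$ be a field of random signs. Given $Y$, these fields will be independent, and each will be invariant in law under a global change of sign.

Independently of all this, take independent labels $\omega_i$ with $P(\omega_i=j)=2^{-j-1}$ for $j\ge0$. For $j\ge1$, call $u$ a *$j$-site* if $\omega_u=j$ and $\omega_{u+1}=0$. This has probability $p_j=2^{-j-2}$. The pairs $\{u,u+1\}$ belonging to different such sites are disjoint.

At each $j$-site $u$, let $(X_u,X_{u+1})$ be $(Y_u,Y_{u+1})$ arranged in decreasing order if $\zeta_u^{(j)}=1$, and in increasing order otherwise. At all remaining indices put $X_i=Y_i$. Each sign is uniform given $Y$, so $X_i$ has law $\nu$. If all signs were independent and uniform, the $X_i$ would be independent.

Let $Y_u^{+1}$ and $Y_u^{-1}$ be the maximum and the minimum of $Y_u,Y_{u+1}$.

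LEMMA 3.5. *Let $n\ge3$, $T=Y_2+\cdots+Y_{n-1}$ and $\rho_{j,n}=E(\zeta_0^{(j)}\zeta_n^{(j)}\mid Y)$. If $\psi$ is a bounded measurable function or a polynomial, then*

$$E\psi(S_n)-E\psi(S_n')=\sum_jp_j^2E[\rho_{j,n}\Delta\psi],$$

*where*

$$\Delta\psi=-\frac14\sum_{e,e'=\pm1}ee'\,\psi(T+Y_0^e+Y_n^{e'}).$$

PROOF. Reordering a pair inside $[1,n]$ does not change $S_n$, so only the signs used at $0$ and at $n$ matter. Given $Y$ and the labels, these signs are independent and uniform unless both indices are $j$-sites for the same $j$. In that event they take the values $(s,s')$ with probability $(1+ss'\rho_{j,n})/4$, and then $S_n=T+Y_0^{-s}+Y_n^{s'}$. Subtract the same expression with $\rho_{j,n}=0$. □

Let $\nu_*$ be half the difference of the laws of $Y_0^{+1}$ and $Y_0^{-1}$. If $\psi=I(\cdot\le x)$, then

$$E(\Delta\psi\mid T)=\Lambda(T-x),\qquad\Lambda(s)=-(\nu_**\nu_*)((-\infty,-s]).\tag{3.7}$$

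The function $\Lambda$ is integrable and of bounded variation. Below, $ds$ means Lebesgue measure, or counting measure on $\mathbb Z$ in the lattice case.

The Fourier transform of $\Lambda(s)\,ds$ has modulus $|\hat\nu_*(t)|^2/|t|$, or $|\hat\nu_*(t)|^2/|2\sin(t/2)|$ in the lattice case. This is nonzero for small $t\ne0$, because $\hat\nu_*'(0)=\iota E|Y_0-Y_1|/2\ne0$. We can therefore fix a real Schwartz function $f$ such that $\int f\Lambda\,ds>0$ and $\hat f$ has compact support in $\{0<|t|<\pi\}$.

On that support $|\varphi|\le e^{-c}$. Fourier inversion gives

$$\sup_x\big|E[f(S_k'-x)(S_k')^r]\big|\le C(r)e^{-ck},\qquad r\ge0.\tag{3.8}$$

The local limit theorem [Petrov (1975) in the lattice case, Stone (1965) otherwise] gives

$$\sqrt n\,E[(f\Lambda)(T-x_n)]\to(2\pi\operatorname{Var}Y_0)^{-1/2}\int f\Lambda\,ds,\tag{3.9}$$

uniformly over the $x_n$ allowed in Theorem 2.2.

We now define the signs for Theorem 2.2. Constants depend only on $\nu$ and $\varepsilon$. Put $\delta=\varepsilon/2$ and $A_n=n^{1/2+\delta/2}(r_n+n^{-3/2})$. Fix $j$, write $N=N_j$, and drop the superscript $j$. Then

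$$\sum_{N\le n<2N}A_n^2\le CN^{-1/2-\delta}.\tag{3.10}$$

For $N\le v-u<2N$ put

$$w_{uv}=A_{v-u}f(Y_{u+2}+\cdots+Y_{v-1}-x_{v-u}),$$

and put $w_{uv}=0$ otherwise. For a finite interval $J$ define

$$D_J=\sum_{r\ge0}\ \sum_{\substack{u_1<v_1<\cdots<u_r<v_r\\\text{all in }J}}\ \prod_{i=1}^rw_{u_iv_i}\zeta_{u_i}\zeta_{v_i}.\tag{3.11}$$

Let $E_\zeta$ denote averaging over independent uniform signs. Then $E_\zeta D_J=1$, but $D_J$ may be negative. Let $\tilde D_J=D_J^+/E_\zeta D_J^+$.

Cut each bond $(i,i+1)$ independently with probability $1/N$, independently for different $j$ and independently of $Y$. This divides $\mathbb Z$ into *$j$-segments*. Given $Y$ and all cuts, let the signs on different segments and for different $j$ be independent, with density $\tilde D_J$ on the segment $J$. This defines a stationary sequence $\{X_i\}$.

Call $J$ *short* if $|J|\le N^{1+\delta/2}$. The $j$-segment containing a given index is short except with probability at most $C\exp(-N^c)$.

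LEMMA 3.6. *If $J$ is short, then with respect to the product of the law of $Y$ and the uniform law of the signs,*

$$\|D_J-1\|_2\le CN^{-\delta/4},\qquad\|\tilde D_J-D_J\|_1\le C\exp(-N^c).$$

PROOF. Fix $n\in[N,2N)$, and put $F_u=f(Y_{u+2}+\cdots+Y_{u+n-1}-x_n)^2$. By the Kolmogorov–Rogozin concentration inequality [Petrov (1975)],
$$\sup_xEf(S_k'-x)^2\le C(1+k)^{-1/2}.$$
Let $u_1\le\cdots\le u_q$ lie in an interval of length $N/2$. The sum defining $F_{u_i}$ contains $u_i-u_{i-1}$ variables that occur in none of the earlier sums. Successive conditioning gives

$$E\prod_{i=1}^qF_{u_i}\le C^qN^{-1/2}\prod_{i=2}^q(1+u_i-u_{i-1})^{-1/2}.$$

So the sum of $F_u$ over such an interval has $L^q$ norm at most $Cq\sqrt N$.

Put $Q=\sum_{u,v\in J}w_{uv}^2$. Cover $J$ by $CN^{\delta/2}$ such intervals and use (3.10). This gives

$$\|Q\|_q\le CqN^{-\delta/2},\qquad q=1,2,\dots.\tag{3.12}$$

Distinct terms of (3.11) are orthogonal, and the weights within one term are independent. Hence $\|D_J-1\|_2^2\le e^{EQ}-1\le CN^{-\delta/2}$.

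Given $Y$, the $r$th term of (3.11) is a homogeneous polynomial of degree $2r$ in the signs, with $L^2$ norm at most $Q^{r/2}$. By the inequality of Bonami (1970), its $L^q$ norm is at most $(q-1)^rQ^{r/2}$ for $q\ge2$.

Take $q=\lceil N^{\delta/16}\rceil$. By (3.12), $P(Q>N^{-\delta/4})\le2^{-q}$. On the complementary event, $(E_\zeta|D_J-1|^q)^{1/q}\le2qN^{-\delta/8}\le1/2$. Therefore $P(D_J<0)\le2^{1-q}$. Finally,

$$\|\tilde D_J-D_J\|_1\le2\|D_J^-\|_1\le2\|D_J\|_2P(D_J<0)^{1/2}.\qquad\square$$

PROOF OF THEOREM 2.2. *Parts* (ii) *and* (iii). If $0$ and $n$ lie in different $j$-segments, their signs are conditionally uncorrelated. If both lie in $J$, then $E_\zeta[\zeta_0\zeta_nD_J]=w_{0n}$. Lemma 3.6 thus gives

$$\rho_{j,n}=(1-1/N_j)^nw^{(j)}_{0n}+\epsilon_{j,n},\qquad|\epsilon_{j,n}|\le C,\quad E|\epsilon_{j,n}|\le C\exp(-N_j^c).$$

If $N_j\le\sqrt n$, then $w^{(j)}_{0n}=0$ and $|\rho_{j,n}|\le(1-1/N_j)^n\le e^{-\sqrt n}$. Hence $\sum_jp_j^2\|\epsilon_{j,n}\|_2\le C\exp(-n^c)$.

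If $\psi$ is a polynomial, then $E(\Delta\psi\mid T)$ is a polynomial in $T$. Lemma 3.5 and (3.8) therefore prove (ii).

For $N_j\le n<2N_j$, Lemma 3.5, (3.7) and (3.9) give

$$P(S_n\le x_n)-P(S_n'\le x_n)\ge cp_j^2n^{\delta/2}(r_n+n^{-3/2})-C\exp(-n^c).$$

By the growth of $N_j$, the number $\inf_jp_j^2N_j^{\delta/2}$ is as large as we wish when $N_1$ is large. So the right side exceeds $r_n+C_1n^{-3/2}$ for any prescribed $C_1$. By (ii), the functions $\Psi_n$ for $S_n$ and for $S_n'$ differ by $O(\exp(-n^c))$. The remainder for $S_n'$ is $O(n^{-3/2})$. This proves (iii).

*Part* (iv) *and the Cramér condition.* By Lemma 3.6, making the signs on a short $j$-segment uniform changes the law by at most $CN_j^{-\delta/4}$ in total variation. The expected number of $j$-segments meeting $[0,N_1]$ is at most two, and all are short except with probability $C\exp(-N_j^c)$. Summing over $j$ proves (iv).

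Next, for every $j$, make the signs uniform on the $j$-segment containing $0$. This costs at most $CN_1^{-\delta/4}$. After this change, $Y_0$ is independent of all signs, all labels and the other $Y_i$. On the event $\{\omega_{-1}=\omega_0=0\}$, which has probability $1/4$, we have $X_0=Y_0$ and no other $X_i$ involves $Y_0$. Since $\Gamma(t)=\sup|E[We^{\iota tX_0}]|$ over functions $W$ of $(X_i)_{i\ne0}$ bounded by one,

$$\Gamma(t)\le\tfrac34+\tfrac14|\varphi(t)|+CN_1^{-\delta/4}.$$

For large $N_1$ this gives the second assertion of (i).

*The mixing rate.* Let $\Omega_i=(Y_i,\zeta_i^{(1)},\zeta_i^{(2)},\dots)$. The variable $X_i$ depends only on $\Omega_l$ and $\omega_l$ with $|l-i|\le1$, so it suffices to treat $\{\Omega_i\}$.

Let $k$ be large, let $B=\{1,\dots,k\}$, and let $B_0$ be the middle third of $B$. Call $j$ *small* if $N_j\le\sqrt k$ and *large* if $N_j\ge\exp(k^{1/4})$. At most one $j$ is neither.

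Modify the construction as follows. For small $j$, also cut every bond touching $B_0$. For all other $j$, also cut every bond touching $B$. After this modification, $(\Omega_i)_{i\le0}$ and $(\Omega_i)_{i>k}$ are independent. It remains to show that the modification changes the law of $(\Omega_i)_{i\notin B}$ by at most $C\exp(-k^c)$ in total variation. We make the changes in three stages.

For small $j$, the segments meeting $\mathbb Z\setminus B$ are unchanged if each outer third of $B$ already contains a cut. This fails with probability at most $C\exp(-\sqrt k/4)$, and there are at most $\sqrt k$ small indices.

For any other $j$, only the segments $J\ni0$ and $J'\ni k+1$ are relevant. They are replaced by $J_-=J\cap(-\infty,0]$ and $J_+=J'\cap(k,\infty)$. At a total cost of $C\exp(-k^c)$ we may assume that these segments are short. For large $j$, all the densities involved are within $CN_j^{-\delta/4}$ of $1$ in $L^1$. The sum of these errors is at most $C\exp(-k^c)$.

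Treat the remaining $j$, if there is one, last. Condition on the cuts. By Lemma 3.6, we may replace $\tilde D$ by $D$ on $J,J',J_-$ and $J_+$ at a cost of $C\exp(-k^c)$. Now average over the signs in $B$. This removes every term of (3.11) with an endpoint in $B$. If $J\ne J'$, exactly $D_{J_-}D_{J_+}$ remains. If $J=J'$, there remains

$$D_{J_-}D_{J_+}+\sum_{\substack{u,v\in J\\u\le0,\ v>k}}D_{J\cap(-\infty,u)}\,w_{uv}\zeta_u\zeta_v\,D_{J\cap(v,\infty)}.\tag{3.13}$$

The conditional laws of the other sign fields no longer involve $(Y_i)_{i\in B_0}$. We may thus integrate these variables out of (3.13). By (3.8), this replaces each $w_{uv}$ by a quantity bounded by $Ce^{-ck}$. There are at most $4N_j^2\le4\exp(2k^{1/4})$ nonzero terms, and in each the product of the two $D$ factors has bounded $L^1$ norm. So the sum contributes at most $Ce^{-ck}$. This completes the proof. □

PROOF OF THEOREM 2.3. Use the same reordering, with $\nu$ uniform on $[0,1]$ and with no cuts. Let $n_1<n_2<\cdots$ be large integers to be chosen, and put $\theta_j=2\pi3^j$ and $A_j=2^{-j}/(32n_j)$. In (3.11) take

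$$w_{uv}^{(j)}=A_j\sin\big(\theta_j(Y_{u+2}+\cdots+Y_{v-1}-n_j/2)\big)\quad\text{if }v-u=n_j,$$

and zero otherwise. Dropping $j$, we have

$$D_{[u,v]}=D_{[u,v-1]}+w_{v-n,v}\zeta_{v-n}\zeta_vD_{[u,v-n-1]},$$

where the last term is present only if $v-n\ge u$. Since $(1-2A)^{-n}\le2$, induction shows that $D_{[u,v]}>0$ and

$$|D_{[u,v]}/D_{[u,v-1]}-1|\le2A.\tag{3.14}$$

The same holds at the left end. The $D_J$ are therefore consistent probability densities. Given $Y$, they define the sign fields, which we take independent for different $j$.

For any finite set of indices $j$, expand $\prod_jD^{(j)}_{[-L,L]}$ and integrate out all variables at $0$ and $1$. Terms with an endpoint at $0$ or $1$ vanish. In any other term, each $j$ supplies at most one weight with $u<0$ and $v>1$. A nonempty product of such weights is, as a function of $Y_1$, a combination of exponentials with frequencies $\sum\pm\theta_j\in2\pi\mathbb Z\setminus\{0\}$. It therefore integrates to zero. What remains is $\prod_jD^{(j)}_{[-L,-1]}D^{(j)}_{[2,L]}$. Thus $(\Omega_i)_{i\le-1}$ and $(\Omega_i)_{i\ge2}$ are independent, and $\{X_i\}$ is $4$-dependent.

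Separating the terms with $u\le0\le v$ and using (3.14) gives

$$\Big|D^{(j)}_{[-L,L]}\big/\big(D^{(j)}_{[-L,-1]}D^{(j)}_{[1,L]}\big)-1\Big|\le4(n_j+1)A_j\le2^{-j}/4.$$

By martingale convergence, the conditional law of $Y_0$ given all the other variables dominates $\nu/2$. Considering the event $\{\omega_{-1}=\omega_0=0\}$ again, we get $\Gamma(t)\le7/8+|\varphi(t)|/8$. So (2.1) holds.

Here $\rho_{j,n}=w_{0n}^{(j)}$ exactly. The function $\varphi^{n-2}$ has zeros of order $n-2$ at $\pm\theta_j$, so Lemma 3.5 gives the equality of the moments.

Finally, $\nu_*$ has density $2x-1$ on $[0,1]$, and direct calculation gives $\int\sin(\theta_js)\Lambda(s)\,ds=-4/\theta_j^3$. By Lemma 3.5 and the local limit theorem, the difference of probabilities at $n=n_j$ has absolute value at least $c_jn_j^{-3/2}$ when $n_j$ is large. Here $c_j>0$ depends only on $j$. Choose $n_j$ so large that also $\delta_{n_j}\le c_j$. □

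PROOF OF COROLLARY 2.1. We have $\hat\xi_n\le y$ if and only if $\sum_{i\le n}I(X_i\le y)\ge\lceil np\rceil$. By Example 2.2, Theorem 2.1 applies to these sums uniformly for $y$ near $\xi_p$. Evaluate $1-\Psi_n$ at $\lceil np\rceil-1/2$. By (3.2), it equals the stated expansion up to $O(n^{-1})$.

For sharpness, apply Theorem 2.2 with $\nu$ the Bernoulli law of mean $p$ and with $x_n=\lceil np\rceil-1$. Take $r_n=n^{-3/4-\varepsilon/2}$ for $n\in\{N_j\}$ and $r_n=0$ otherwise. Call the resulting sequence $\{Z_i\}$.

Let $U_i$ be independent uniform variables, independent of $\{Z_i\}$. Put $X_i=F^{-1}(pU_i)$ if $Z_i=1$, and $X_i=F^{-1}(p+(1-p)U_i)$ otherwise. This sequence has marginal $F$, has the same bound on $\beta(k)$, and satisfies $I(X_i\le\xi_p)=Z_i$ almost surely. Parts (i) and (ii) of Theorem 2.2 give (Q). They also show that the expansion at $\xi_p$ is the same as under independence, where its remainder is $O(n^{-1})$. Part (iii) completes the proof. □

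PROOF OF COROLLARY 2.2. (a) Let $\ell=\lfloor n^{1/4}\rfloor$, and let $\hat\lambda$ be the sample skewness of the first $b=\lfloor n/\ell\rfloor$ nonoverlapping block sums of length $\ell$. By (3.2), the standardized block sums have bounded twelfth moments. By mixing, their first three powers have uniformly summable covariances. Hence $\hat\lambda=\lambda_{3,\ell}+O_P(b^{-1/2})$, and (3.2) gives

$$\hat\lambda\sqrt{\ell/n}=\lambda_{3,n}+O(\ell^{-1}n^{-1/2})+O_P(\ell/n)=\lambda_{3,n}+O_P(n^{-3/4}).$$

Take $\hat G_n=\Phi-\hat\lambda\sqrt{\ell/n}\,\Phi^{(3)}/6$ and apply Theorem 2.1.

(b) Apply Theorem 2.2 with $\nu$ standard normal, $N_1=n$, $x_n=0$ and $r_n=n^{-3/4-\varepsilon/2}$, all other $r_m$ being zero. The resulting sequence and the independent normal sequence both belong to $\mathcal P(a,M)$. Their values of $G_n(0)$ differ by more than $2n^{-3/4-\varepsilon}$, so the events on which the estimator succeeds under the two laws are disjoint. By (iv), the two probabilities of failure add up to at least $1-Cn^{-c}$. □
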